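\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[width=16.00cm, height=24.00cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\pr}{\mathfrak{p}}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Hardy and Hardy-Littlewood inequalities for Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hardy's inequality for Dirichlet series: the sum $\sum_{n\ge2}|a_n|/(\sqrt n\log n)$ is bounded by a constant times the norm of $\sum a_nn^{-s}$ in $\Hc_1$. This answers a question of Brevig, Perfekt, Seip, Siskakis and Vukoti\'c, and shows that the multiplicative Hilbert matrix has a bounded symbol. More generally, we obtain the Hardy-Littlewood inequalities in $\Hc_p$ for every $0<p<\infty$, with optimal weights. They follow from an extension of Helson's inequality in which summable weights are replaced by flows on a tree of integers. For vector-valued series, Hardy's inequality holds in subspaces of $L_1$ but not in all spaces of cotype $2$, while a Fej\'er-Riesz inequality holds in every Banach space.
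\end{abstract}

\section{Introduction}

The Hardy spaces $\Hc_p$ of Dirichlet series were introduced in \cite{HeLiSe97} for $p=2$ and in \cite{Ba02} for other exponents. When $p\neq2$, a basic task is to compare the norm of a series with the size of its coefficients. The Hausdorff-Young inequalities do so on any compact abelian group, and hence in $\Hc_p$. On the disc there are finer tools, which take the position of each coefficient into account. These are the inequalities of Hardy and Littlewood (see \cite{Du70}), which state that
\begin{equation}\label{classical}
\sum_{k=0}^\infty |c_k|^p(k+1)^{p-2}\le C\Big\|\sum_{k=0}^\infty c_kz^k\Big\|_{H_p(\T)}^p
\end{equation}
for $0<p\le2$, and that the reverse estimate holds for $2\le p<\infty$. The case $p=1$ is Hardy's inequality.

Brevig, Perfekt, Seip, Siskakis and Vukoti\'c \cite{BPSSV16} asked whether its analogue for Dirichlet series,
\begin{equation}\label{hardy}
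|a_1|+\sum_{n=2}^\infty\frac{|a_n|}{\sqrt n\,\log n}\le C\Big\|\sum a_nn^{-s}\Big\|_{\Hc_1},
\end{equation}
is true (see also \cite{SaSe16}). The weaker version without absolute values inside the sum amounts to the existence of a bounded symbol for the multiplicative Hilbert matrix $\big((mn)^{-1/2}/\log(mn)\big)_{m,n\ge2}$.

The classical arguments are not available here. Functions in $\Hc_1$ do not admit weak factorization, since Nehari's theorem fails \cite{OrSe12}. The local embedding of $\Hc_1$ into the Hardy space of a half-plane, which would give the weaker version, is also false \cite{Ha20}. The main general tool has been Helson's inequality \cite{He06},
\begin{equation}\label{helson1}
\Big(\sum_{n=1}^\infty\frac{|a_n|^2}{d(n)}\Big)^{\frac12}\le\Big\|\sum a_nn^{-s}\Big\|_{\Hc_1},
\end{equation}
together with its versions for other exponents \cite{BoHeSe15,BBSS19}. By the Cauchy-Schwarz inequality it gives \eqref{hardy} with $(\log n)^{1+\delta}$ in place of $\log n$, for any $\delta>0$. The related functionals $\sum a_nn^{-1/2}(\log n)^{-\beta}$ on $\Hc_p$ were studied in \cite{BaBr19,BBSS19}. To our knowledge, the critical case $\beta=1/p$ had not been settled for $p\le1$.

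In Theorem~\ref{HL} we prove \eqref{hardy}, and in fact the whole analogue of \eqref{classical}. For $0<p<2$ we have
\begin{equation}\label{HLintro}
\sum_{n=1}^\infty|a_n|^p\big(n(\log 2n)^{\kappa}\big)^{\frac p2-1}\le C\Big\|\sum a_nn^{-s}\Big\|_{\Hc_p}^p,\qquad \kappa=\Big(\frac p2\Big)^{\frac p{p-2}},
\end{equation}
and the reverse estimate holds for $2<p<\infty$. The logarithmic factor is optimal for every $p$, and it is not the one that interpolation would predict. The main tool is Theorem~\ref{main}. By duality, Helson's inequality is a family of weighted estimates indexed by summable sequences. We show that the sequence need not be summable: it is enough that it be a flow on a natural tree structure of $\N$.

Carando, Marceca and Sevilla-Peris \cite{CaMaSe20} obtained Hausdorff-Young type inequalities for series with coefficients in a Banach space $X$ with type or cotype. If $X$ has cotype $2$, then $\sum\|a_n\|n^{-\sigma}$ is controlled by the norm of $\Hc_1(X)$ for every $\sigma>1/2$ (see \cite{CaDeSe14} and \cite[Corollary~3.6]{CaMaSe20}). Theorem~\ref{vector} reaches $\sigma=1/2$, with the optimal logarithm, for subspaces of $L_1$. Proposition~\ref{example} shows that neither cotype $2$ nor the vector-valued form of \eqref{helson1} is enough for this. On the other hand, Theorem~\ref{FR} shows that the version of \eqref{hardy} without absolute values holds in every Banach space.

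The proof of Theorem~\ref{main} is given in Section~\ref{proofs}. As in \cite{Ba02,He06} and \cite[Theorem~3.8]{CaMaSe20}, we iterate an inequality in one variable, and so we cannot lose any constant along the way. The new point is an equivalent renorming of $L_1$ for which each step of the iteration leaves a surplus. Adding up these surpluses gives the theorem.

\section{Definitions and first results}

We write $\pr_1<\pr_2<\cdots$ for the primes, and $\pr$ for an arbitrary prime. The largest prime factor of $n$ is denoted by $P(n)$, with $P(1)=1$. If $n=\pr_1^{\alpha_1}\cdots\pr_k^{\alpha_k}$, we put $z^{\alpha(n)}=z_1^{\alpha_1}\cdots z_k^{\alpha_k}$. Integrals over tori are taken with respect to the normalized Haar measure. Unless otherwise stated, $C$ and $c$ are positive constants that depend only on the exponents involved. The notation $A\asymp B$ means $cA\le B\le CA$.

Let $X$ be a complex Banach space and $0<p<\infty$. The Bohr lift of an $X$-valued Dirichlet polynomial $D=\sum a_nn^{-s}$ is $f(z)=\sum a_nz^{\alpha(n)}$, and
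\[
\|D\|_p=\|f\|_p=\Big(\int_{\T^\infty}\|f(z)\|^p\,dz\Big)^{\frac1p}.
\]
The space $\Hc_p(X)$ is the corresponding completion, and $\Hc_p=\Hc_p(\mathbb C)$ (see \cite{DGMS19}, and \cite{BBSS19} for $p<1$). We prove our inequalities for polynomials, and they extend by density. An upper estimate for $\|D\|_p$ means that $D$ belongs to the space whenever the bound is finite.

Let $d_\beta$ be the multiplicative function with $d_\beta(\pr^i)=\beta(\beta+1)\cdots(\beta+i-1)/i!$, so that $d_2=d$ is the divisor function. We define
\[
\omega_p(n)=\begin{cases}1/d_{2/p}(n)&\text{if }0<p\le2,\\ d_{p/2}(n)&\text{if }2\le p<\infty.\end{cases}
\]
The number $w_i=\omega_p(\pr^i)$ does not depend on $\pr$, and $w_0=1$, $w_1=p/2$. We use two known inequalities for functions $\phi=\sum\phi_iz^i$ in $H_p(\T)$:
\begin{align}
\sum_{i\ge0}w_i|\phi_i|^2&\le\|\phi\|_p^2&&\text{for }0<p\le2,\label{K}\\
\|\phi\|_p^2&\le\sum_{i\ge0}w_i|\phi_i|^2&&\text{for }2\le p<\infty.\label{L}
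\end{align}
The first one is Carleman's inequality when $p=1$, and is due to Kulikov \cite{Ku22} in general. The second one is due to Llinares \cite{Ll24}. When $2/p$ or $p/2$ is an integer, they go back to Burbea \cite{Bu87}. The passage to several variables is also well known.

\begin{proposition}\label{tensor}
Let $f=\sum_iz_1^if_i(z_2,z_3,\ldots)$ be the Bohr lift of a scalar Dirichlet polynomial $D=\sum a_nn^{-s}$. For $0<p\le2$ we have
\[
\sum_iw_i\|f_i\|_p^2\le\|f\|_p^2\qquad\text{and}\qquad\sum_n\omega_p(n)|a_n|^2\le\|D\|_p^2.
\]
Both inequalities are reversed for $2\le p<\infty$.
\end{proposition}
\begin{proof}
Apply \eqref{K} or \eqref{L} in the variable $z_1$. Then use Minkowski's inequality in $L_{p/2}$, which is reversed for $p\le2$. This gives the first inequality, and the second follows by iteration.
\end{proof}

We make $\N$ into a tree with root $1$ by declaring the \emph{children} of $n$ to be the elements of
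\[
\ch(n)=\{n\pr^i\colon \pr>P(n),\ i\ge1\}.
\]
Every integer greater than $1$ is a child of exactly one integer. A \emph{flow} is a function $\mu\colon\N\to(0,1]$ such that
\[
\sum_{m\in\ch(n)}\mu(m)\le\mu(n)\qquad\text{for every }n.
\]
The flows that we need come from Erd\H{o}s's argument on primitive sets \cite{Er35}.

\begin{lemma}\label{erdos}
Let $h$ be a positive multiplicative function such that $h(\pr^i)$ does not depend on $\pr$ and grows at most polynomially in $i$. Put $\kappa=h(\pr)$. Then there is a flow $\mu$ such that
\[
\mu(n)\asymp\frac{h(n)}{n\,(\log 2P(n))^{\kappa}},
\]
with constants depending on $h$.
\end{lemma}
\begin{proof}
Let $Z_\pr=\sum_{i\ge0}h(\pr^i)\pr^{-i}=1+\kappa/\pr+O(\pr^{-2})$, and define
\[
\mu(n)=\frac{h(n)}n\prod_{\pr\le P(n)}Z_\pr^{-1}.
\]
The estimate follows from Mertens' theorem. We have $\mu(1)=1$, and
\[
\sum_{m\in\ch(n)}\mu(m)=\mu(n)\sum_{\pr>P(n)}(1-Z_\pr^{-1})\prod_{P(n)<\pr'<\pr}Z_{\pr'}^{-1}\le\mu(n),
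\]
because the last sum telescopes.
\end{proof}

These flows are not summable, since their mass on $\{n\colon P(n)=\pr\}$ is $1-Z_\pr^{-1}\asymp1/\pr$. This divergence is the reason why Proposition~\ref{tensor} and H\"older's inequality fall short of \eqref{hardy} and \eqref{HLintro}.

\section{Flows and Hardy-Littlewood inequalities}

In this section we state our extension of Helson's inequality and deduce the Hardy-Littlewood inequalities from it. We then turn to vector-valued series.

\subsection{An extension of Helson's inequality}

\begin{theorem}\label{main}
For every $0<p<\infty$ there is a constant $C$ such that, for every flow $\mu$ and every scalar Dirichlet series $D=\sum a_nn^{-s}$, the following hold:
\begin{enumerate}[label=(\alph*)]
\item\label{maina} if $p<2$ and $D\in\Hc_p$, then
\[
\sum_{n=1}^\infty\mu(n)^{1-\frac p2}\,\omega_p(n)^{\frac p2}\,|a_n|^p\le C\|D\|_p^p\,;
\]
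\item\label{mainb} if $p>2$, then
\[
\|D\|_p^p\le C\sum_{n=1}^\infty\mu(n)^{1-\frac p2}\,\omega_p(n)^{\frac p2}\,|a_n|^p.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Any positive sequence with sum at most $1$ is dominated by a flow, namely by its sum over $n$ and all the descendants of $n$. Hence, by the converse of H\"older's inequality, Theorem~\ref{main} contains the second inequality of Proposition~\ref{tensor} up to a constant. For $p=1$ it reads
\[
\sum_{n=1}^\infty|a_n|\sqrt{\frac{\mu(n)}{d(n)}}\le C\|D\|_1.
\]
\end{remark}

The proof is postponed to Section~\ref{proofs}, and we outline it here.

\paragraph{Structure of the proof.}
The main difficulty lies in part~\ref{maina}. A flow tells us how to split a unit mass among the powers of $z_1$, then among the powers of $z_2$, and so on. Each splitting is governed by \eqref{K}, which is sharp, so the $L_p$ norm leaves no room to spare. However, functions of constant modulus satisfy Parseval's identity, which is better than \eqref{K}. Lemma~\ref{stability} makes this quantitative: a near extremal function has to be close to a constant or to have an oscillating modulus.

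To detect the oscillation we replace $\int|f|^p$ by $\int\Psi(|f|^p)$, in the spirit of Burkholder's method of special functions. The function $\Psi$ is strictly convex but has linear growth, and Lemma~\ref{onevariable} shows that it produces a surplus. Optimizing over a scale parameter gives a functional $\M$ that is equivalent to the $L_1$ norm. In Lemma~\ref{step} we show that the surplus for $\M$ dominates the constant term of $f$. A telescoping sum completes the proof.

\subsection{Hardy-Littlewood inequalities}

We allow an exponent $r$ on the coefficients that may differ from $p$. The logarithm of $n$ can even be replaced by that of its largest prime factor.

\begin{theorem}\label{HL}
Let $0<p\le r<2$ or $2<r\le p<\infty$, and put $\kappa=(p/2)^{r/(r-2)}$. Let $L(n)$ be either $(\log 2P(n))^\kappa$ or $(\log 2n)^\kappa$. Then scalar Dirichlet series $D=\sum a_nn^{-s}$ satisfy
\begin{align}
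\Big(\sum_{n=1}^\infty|a_n|^r\big(nL(n)\big)^{\frac r2-1}\Big)^{\frac1r}&\le C\|D\|_p&&\text{if }p<2,\label{HL1}\\
\|D\|_p&\le C\Big(\sum_{n=1}^\infty|a_n|^r\big(nL(n)\big)^{\frac r2-1}\Big)^{\frac1r}&&\text{if }p>2.\label{HL2}
\end{align}
In each case, the inequality fails for every positive function $L$ with $L(n)=o((\log n)^\kappa)$.
\end{theorem}
\begin{proof}
Let $\mu$ be the flow given by Lemma~\ref{erdos} for $h=\omega_p^{r/(r-2)}$. Note that $h(\pr)=\kappa$ and $h^{1-r/2}\omega_p^{r/2}=1$. If $b_n=(\omega_p(n)/\mu(n))^{1/2}|a_n|$, then
\[
\|b\|_{\ell_r(\mu)}^r=\sum_n\mu(n)^{1-\frac r2}\omega_p(n)^{\frac r2}|a_n|^r\asymp\sum_n|a_n|^r\big(n(\log2P(n))^\kappa\big)^{\frac r2-1}.
\]
Suppose that $p<2$. Theorem~\ref{main} and Proposition~\ref{tensor} bound the norms of $b$ in $\ell_p(\mu)$ and $\ell_2(\mu)$ by $C\|D\|_p$. H\"older's inequality then gives the same bound in $\ell_r(\mu)$.

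Suppose now that $p>2$ and $\|b\|_{\ell_r(\mu)}=1$. Write $D=D_1+D_2$, where $D_1$ consists of the terms with $b_n>1$. Proposition~\ref{tensor} gives $\|D_1\|_p\le1$, and Theorem~\ref{main} gives $\|D_2\|_p\le C$. This proves both inequalities for the first choice of $L$. The second choice follows because $P(n)\le n$.

To prove optimality, consider for $y\ge3$ the polynomial
\begin{equation}\label{test}
D_y=\prod_{\pr\le y}\big(1+\kappa^{1/r}\pr^{-1/2}\pr^{-s}\big)=\sum_n a_{n}^{(y)}n^{-s}.
\end{equation}
We have $\int_\T|1+tz|^p\,dz=1+p^2t^2/4+O(t^4)$ for small $t>0$, and $\frac p2\kappa^{2/r}=\kappa$. By Mertens' theorem,
\[
\|D_y\|_p^r\asymp(\log y)^{r\kappa/2}\qquad\text{and}\qquad\sum_n|a_n^{(y)}|^rn^{\frac r2-1}=\prod_{\pr\le y}\Big(1+\frac\kappa\pr\Big)\asymp(\log y)^\kappa.
\]
Normalize the terms of the last sum to a probability on $\N$, with expectation $\E_y$. For every positive $L$ we get
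\begin{equation}\label{ratio}
\sum_n|a_n^{(y)}|^r\big(nL(n)\big)^{\frac r2-1}\asymp\|D_y\|_p^r\ \E_y\Big[\Big(\frac{L(n)}{(\log y)^\kappa}\Big)^{\frac r2-1}\Big].
\end{equation}
Moreover,
\begin{equation}\label{moment}
\E_y\big[n^{1/\log y}\big]\le\exp\Big(\kappa\sum_{\pr\le y}\frac{\pr^{1/\log y}-1}{\pr}\Big)\le\exp\Big(\frac{2\kappa}{\log y}\sum_{\pr\le y}\frac{\log\pr}\pr\Big)\le C.
\end{equation}
Hence each moment of $\log 2n/\log y$ is bounded uniformly in $y$.

If $L(n)=o((\log n)^\kappa)$, then for each $\delta>0$ we have $L(n)\le\delta(\log2n)^\kappa+C_\delta$. So all the positive moments of $L(n)/(\log y)^\kappa$ tend to $0$ as $y\to\infty$. The expectation in \eqref{ratio} therefore tends to $0$ if $r>2$. By Jensen's inequality, it tends to $\infty$ if $r<2$.
\end{proof}

Taking $r=1$ we obtain Hardy's inequality and its counterpart for $p<1$.

\begin{corollary}\label{corhardy}
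\begin{enumerate}[label=(\alph*)]
\item For $0<p\le1$, every $D=\sum a_nn^{-s}\in\Hc_p$ satisfies
\[
|a_1|+\sum_{n=2}^\infty\frac{|a_n|}{\sqrt n\,(\log n)^{1/p}}\le C\|D\|_p.
\]
In particular, \eqref{hardy} holds.
\item If $|\varrho(n)|\le1/(\sqrt n\log n)$ for $n\ge2$, and $|\varrho(1)|\le1$, then there is $\varphi\in L_\infty(\T^\infty)$ with $\|\varphi\|_\infty\le C$ and $\widehat\varphi(\alpha(n))=\varrho(n)$ for every $n$. In particular, the multiplicative Hilbert matrix has a bounded symbol.
\item Let $\eta\ge0$ be a non-increasing sequence. Then $\sum\eta(n)|a_n|/\sqrt n$ converges for every $\sum a_nn^{-s}\in\Hc_1$ if and only if $\eta(n)=O(1/\log n)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is \eqref{HL1} with $r=1$ and $\kappa=2/p$. By (a), the functional $D\mapsto\sum\varrho(n)a_n$ is bounded on $\Hc_1$. Extending it to $L_1(\T^\infty)$ by the Hahn-Banach theorem gives (b).

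Sufficiency in (c) follows from (a). Conversely, if the series always converges, the closed graph theorem bounds it by a multiple of $\|D\|_1$. Take $D_y$ as in \eqref{test} with $p=r=1$. By \eqref{moment}, there is an absolute constant $k\in\N$ such that the integers $n\le y^k$ carry half of the sum $\sum|a_n^{(y)}|n^{-1/2}\asymp(\log y)^2$. Since $\|D_y\|_1\asymp\log y$, we get $\eta(y^k)=O(1/\log y)$ for integers $y\geq3$. Monotonicity gives the conclusion.
\end{proof}

\begin{remark}
For $r=p$, the exponent $\kappa$ increases strictly from $2$ to $e$ as $p$ goes from $1$ to $2$. Interpolation between \eqref{hardy} and Parseval's identity would give $\kappa=2$, which is false for $1<p<2$. This agrees with the failure of interpolation for the spaces $\Hc_p$ found in \cite{BaMa19}.
\end{remark}

\subsection{Vector-valued Dirichlet series}

Theorem~\ref{main} has the same exponent on both sides, so it extends to coefficients in $L_p$.

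\begin{theorem}\label{vector}
Let $0<p<\infty$, $p\neq2$, and let $X$ be a Banach space isomorphic to a subspace of some $L_p(\Omega)$. Then Theorem~\ref{main}, and \eqref{HL1} and \eqref{HL2} with $r=p$, hold for $X$-valued series with constants depending on $X$. In particular, if $X$ embeds in $L_1$, then
\begin{equation}\label{vhardy}
\sum_{n=2}^\infty\frac{\|a_n\|}{\sqrt n\,\log n}\le C\|D\|_{\Hc_1(X)}.
\end{equation}
\end{theorem}
\begin{proof}
Apply the scalar inequality to $\sum a_n(\xi)n^{-s}$ for each $\xi\in\Omega$, and integrate using Fubini's theorem.
\end{proof}

For example, \eqref{vhardy} holds for $X=L_q$ with $1\le q\le2$. The following example has cotype $2$, and it is $2$-uniformly $PL$-convex by the first assertion below. Thus the hypotheses used in \cite{CaMaSe20} do not suffice for \eqref{vhardy}.

\begin{proposition}\label{example}
The space $X=\ell_2(L_1(\T^\infty))$ satisfies Helson's inequality \eqref{helson1} with constant $1$, but it does not satisfy \eqref{vhardy}.
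\end{proposition}
\begin{proof}
Let $f=(f_k)_k$ be an $X$-valued polynomial with coefficients $a_n=(a_{n,k})_k$. Minkowski's inequality and \eqref{helson1} give
\[
\Big(\sum_n\frac{\|a_{n,k}\|_{L_1}^2}{d(n)}\Big)^{\frac12}\le\int_{\T^\infty}\|f_k(z)\|_{L_1}\,dz.
\]
Taking $\ell_2$ norms in $k$ and using Minkowski's inequality again proves the first assertion.

For the second, take $D_y/\|D_y\|_1$ with $p=r=1$. By \eqref{ratio}, \eqref{moment} and Jensen's inequality, the left-hand side of \eqref{hardy} is at least $2c$ for these polynomials, for some absolute $c>0$. Each of their coefficients tends to $0$ as $y\to\infty$. So we can choose disjoint finite sets $I_k\subset\{2,3,\ldots\}$ and scalar polynomials $g_k=\sum b_{n,k}z^{\alpha(n)}$ such that
\[
\|g_k\|_1=1\qquad\text{and}\qquad\sum_{n\in I_k}\frac{|b_{n,k}|}{\sqrt n\log n}\ge c.
\]
Define $f(z)=(g_k(z\,\cdot))_{k\le N}\in X$. By rotation invariance, $\|f(z)\|=\sqrt N$ for every $z$. The $n$th coefficient of $f$ has norm at least $|b_{n,k}|$ for each $k\le N$. Hence the left-hand side of \eqref{vhardy} is at least $cN$.
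\end{proof}

If the norm is taken outside the sum, no geometric hypothesis is needed. This is a consequence of the following inequality of Fej\'er-Riesz type, whose proof is independent of Theorem~\ref{main}.

\begin{theorem}\label{FR}
Let $X\neq\{0\}$ be a Banach space and $0<p<\infty$. For a finite positive measure $\nu$ on $(1/2,\infty)$ the following statements are equivalent:
\begin{enumerate}[label=(\alph*)]
\item there is $A>0$ such that $\nu((1/2,1/2+\delta])\le A\delta$ for every $\delta>0$;
\item there is $B>0$ such that $\int\|D(\sigma)\|^p\,d\nu(\sigma)\le B\|D\|_p^p$ for every $X$-valued Dirichlet polynomial $D$.
\end{enumerate}
In particular, there is an absolute constant $C$ such that, for every such polynomial,
\[
\Big\|\sum_{n\ge2}\frac{a_n}{\sqrt n\,\log n}\Big\|\le C\|D\|_{\Hc_1(X)}.
\]
\end{theorem}
\begin{proof}
Assume (b), and fix $\sigma_0>1/2$. By uniform approximation, (b) applies to the product of a unit vector and $\prod_{\pr\le y}(1-\pr^{-\sigma_0-s})^{-2/p}$. Put $Z=\prod_{\pr\le y}(1-\pr^{-2\sigma_0})^{-1}$. For this series $\|D\|_p^p=Z$, and $\|D(\sigma)\|^p\ge Z^2$ when $1/2<\sigma\le\sigma_0$. Letting $y\to\infty$ we get $\nu((1/2,\sigma_0])\le B/\zeta(2\sigma_0)\le B(2\sigma_0-1)$, which is (a).

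For the converse we need two facts about the Poisson kernels $K_\rho(z)=(1-\rho^2)/|1-\rho z|^2$, $0\le\rho<1$:
\begin{equation}\label{poisson}
\int_\T K_\rho\log K_\rho=-\log(1-\rho^2),\qquad\int_\T\sqrt{K_\rho K_{\rho'}}\le e^{-(\rho-\rho')^2/8}.
\end{equation}
The first one holds because $\log|1-\rho z|$ is harmonic. The second one follows from
\[
|\rho-\rho'|\le\|K_\rho-K_{\rho'}\|_1\le2\big\|\sqrt{K_\rho}-\sqrt{K_{\rho'}}\big\|_2.
\]
Let $f\neq0$ be the Bohr lift of $D$, depending on the first $N$ variables, and let $F=\|f(\cdot)\|^p$. Given $\sigma_1,\ldots,\sigma_J>1/2$, put
\[
Q_k(z)=\prod_{j\le N}K_{\pr_j^{-\sigma_k}}(z_j),\qquad Q=\sum_{k\le J}Q_k.
\]
Since $\log F$ is subharmonic in each variable, Jensen's inequality gives
\[
\log\|D(\sigma_k)\|^p\le\int Q_k\log F\le\log\int F\frac{Q_k}Q+\int Q_k\log Q.
\]
By \eqref{poisson} and Jensen's inequality again,
\[
\int Q_k\log Q=\int Q_k\log Q_k+2\int Q_k\log\sqrt{Q/Q_k}\le\log\zeta(2\sigma_k)+2\log\sum_{l\le J}\int\sqrt{Q_kQ_l}.
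\]
Therefore
\begin{equation}\label{partition}
\|D(\sigma_k)\|^p\le\zeta(2\sigma_k)\Big(\sum_{l\le J}\int\sqrt{Q_kQ_l}\Big)^2\int F\frac{Q_k}Q.
\end{equation}
With $J=1$, this bounds $\|D(\sigma)\|^p$ by $C\|D\|_p^p$ for $\sigma\ge1/2+e^{-1}$.

Now let $\sigma_k$ maximize $\|D(\cdot)\|$ on $[1/2+e^{-k-1},1/2+e^{-k}]$. Since $\sum_\pr\pr^{-1-\delta}=\log(1/\delta)+O(1)$ for $0<\delta\le1$, expanding the square gives
\[
\sum_\pr(\pr^{-\sigma_k}-\pr^{-\sigma_l})^2=|k-l|+O(1).
\]
We may take $N$ as large as we wish in terms of $J$, so \eqref{poisson} yields $\int\sqrt{Q_kQ_l}\le Ce^{-|k-l|/8}$. Then \eqref{partition} gives $e^{-k}\|D(\sigma_k)\|^p\le C\int FQ_k/Q$. Summing over $k\le J$ and letting $J\to\infty$, we obtain
\[
\sum_{k\ge1}e^{-k}\|D(\sigma_k)\|^p\le C\|D\|_p^p.
\]
Hence (a) implies (b). For the last assertion, write
\[
\sum_{n\ge2}\frac{a_n}{\sqrt n\log n}=\int_{1/2}^2(D(\sigma)-a_1)\,d\sigma+\sum_{n\ge2}\frac{a_n}{n^2\log n},
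\]
and use (b) together with $\|a_n\|\le\|D\|_1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofs}

Until the proof of part~\ref{maina} is complete, we fix $0<p<2$ and write
\[
\tau=\frac p2,\qquad\theta=\frac{1+\tau}2,\qquad\varepsilon=\frac{1-\tau}2.
\]
Note that $\tau<\theta<1$, and that $w_i\le\tau$ for $i\ge1$. Our first lemma improves \eqref{K} for functions whose modulus is almost constant.

\begin{lemma}\label{stability}
There is $K\ge1$, depending only on $p$, such that every polynomial $\phi=\sum\phi_iz^i$ with $\|\phi\|_p=1$ satisfies
\[
|\phi_0|^2+\frac1\theta\sum_{i\ge1}w_i|\phi_i|^2\le1+Kv,\qquad\text{where}\quad v=\int_\T(|\phi|^\tau-1)^2.
\]
\end{lemma}
\begin{proof}
Observe that $v\le2$. Let $G=\max\{|\phi|^\tau,1/2\}$ on $\T$. Then
\[
\int(G-1)^2\le v,\qquad\int G^2\le1+v,\qquad|\log G|\le2|G-1|.
\]
Take $H\in H_2(\T)$ with $\operatorname{Re}H=\log G$ on $\T$ and $H(0)$ real. Then $\|H-H(0)\|_2^2\le2\|\log G\|_2^2\le8v$. The outer function $g=e^{H/\tau}$ is bounded and bounded away from zero, and $|g|^p=G^2$ on $\T$. Hence $B=\phi/g$ is analytic, with $|B|\le1$. By Jensen's inequality $g(0)^p\le\int G^2\le1+v\le3$, so that
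\begin{equation}\label{g0}
g(0)^2\le1+Cv.
\end{equation}

Next we estimate $g-g(0)$ on $\T$. Where $G\le2$, the inequality $|e^a-e^b|\le|a-b|\max\{|e^a|,|e^b|\}$ gives $|g-g(0)|\le C|H-H(0)|$. Where $G>2$, we have $|g-g(0)|^p\le2^pG^2\le2^{p+2}(G-1)^2$. Thus $\|g-g(0)\|_p^p\le C(v^\tau+v)\le Cv^\tau$, that is,
\begin{equation}\label{gosc}
\|g-g(0)\|_p\le C\sqrt v.
\end{equation}

Write $\|\psi\|_*=(\sum w_i|\psi_i|^2)^{1/2}$ and decompose
\[
\phi-\phi_0=g(0)(B-B(0))+B(g-g(0)).
\]
By Parseval's identity, $\|B-B(0)\|_*^2\le\tau(1-|B(0)|^2)$. By \eqref{K} and \eqref{gosc}, $\|B(g-g(0))\|_*\le C\sqrt v$. Since $g(0)|B(0)|=|\phi_0|\le1$, it follows from \eqref{g0} that
\[
\|\phi-\phi_0\|_*\le\sqrt{\tau(g(0)^2-|\phi_0|^2)}+C\sqrt v\le\sqrt{\tau(1-|\phi_0|^2)}+C\sqrt v.
\]
As $\theta>\tau$, squaring gives $\|\phi-\phi_0\|_*^2\le\theta(1-|\phi_0|^2)+Cv$, which proves the lemma.
\end{proof}

For $u\ge0$ we define
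\[
\Psi(u)=2u+\varepsilon\big(3-2\sqrt{1+u}\big),\qquad\gamma(u)=\frac{u^2}{(1+u)^{3/2}}.
\]
The function $\Psi$ is convex, and
\begin{equation}\label{elementary}
u\le\Psi(u)\le2u+\varepsilon,\qquad\tfrac14\big(\sqrt{1+u}-\sqrt2\big)\le\gamma(u)\le u.
\end{equation}

\begin{lemma}\label{onevariable}
There is $c>0$, depending only on $p$, with the following property. Let $(\pi_i)_{i\ge0}$ be positive numbers with sum $1$, and let $\phi=\sum\phi_iz^i$ be a polynomial. Put $m=\int_\T|\phi|^p$ and $u_i=(w_i/\pi_i)^\tau|\phi_i|^p$. Then
\[
\sum_{i\ge0}\pi_i\Psi(u_i)+c\,(1-\pi_0)\,\gamma(m)\le\int_\T\Psi(|\phi|^p).
\]
\end{lemma}
\begin{proof}
We may assume that $m>0$. Put $F=|\phi|^p$, $\bar u=\sum\pi_iu_i$ and $v=\int(\sqrt{F/m}-1)^2$. Inequality \eqref{K} says that
\begin{equation}\label{Ku}
\sum_i\pi_iu_i^{1/\tau}\le m^{1/\tau}.
\end{equation}
In particular, $\bar u\le m$. We compare both $\sum\pi_i\Psi(u_i)$ and $\int\Psi(F)$ with $\Psi(m)$.

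Let $\Psi_1(u)=\Psi(u)-u$. Then $\Psi_1'\ge1/2$ and $u\Psi_1''(u)\le\varepsilon/2$, so $\tau u\Psi_1''(u)\le(1-\tau)\Psi_1'(u)$. This means that the increasing function $x\mapsto\Psi_1(x^\tau)$ is concave. By Jensen's inequality and \eqref{Ku}, $\sum\pi_i\Psi_1(u_i)\le\Psi_1(m)$. Hence
\begin{equation}\label{gain1}
\sum_i\pi_i\Psi(u_i)\le\Psi(m)-(m-\bar u).
\end{equation}

On the other hand, since $\int F=m$,
\[
\int\Psi(F)-\Psi(m)=2\varepsilon\Big(\sqrt{1+m}-\int\sqrt{1+F}\Big)=\frac{\varepsilon}{\sqrt{1+m}}\int\big(\sqrt{1+F}-\sqrt{1+m}\big)^2.
\]
Considering separately the cases $F\le m$ and $F\ge m$, we see that
\[
\big|\sqrt{1+F}-\sqrt{1+m}\big|=\big|\sqrt F-\sqrt m\big|\frac{\sqrt F+\sqrt m}{\sqrt{1+F}+\sqrt{1+m}}\ge\frac12\sqrt{\frac m{1+m}}\,\big|\sqrt F-\sqrt m\big|.
\]
So $\int\Psi(F)-\Psi(m)\ge\frac\varepsilon4\gamma(m)v$. Together with \eqref{gain1} and $\gamma(m)\le m$, this gives
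\begin{equation}\label{gain2}
\int\Psi(F)-\sum_i\pi_i\Psi(u_i)\ge\frac\varepsilon4\,\gamma(m)\Big(1-\frac{\bar u}m+v\Big).
\end{equation}

It remains to bound the last factor from below. It does not change when $\phi$ is multiplied by a constant, so we may suppose that $m=1$. Put $\theta_0=1$ and $\theta_i=\theta$ for $i\ge1$. By the weighted arithmetic-geometric mean inequality,
\[
\pi_iu_i=\pi_i^{1-\tau}\big(w_i|\phi_i|^2\big)^\tau\le(1-\tau)\,\pi_i\,\theta_i^{\frac\tau{1-\tau}}+\tau\,\frac{w_i|\phi_i|^2}{\theta_i}.
\]
Summing over $i$ and using Lemma~\ref{stability}, we get
\[
\bar u\le1-c'(1-\pi_0)+Kv,\qquad c'=(1-\tau)\big(1-\theta^{\frac\tau{1-\tau}}\big)>0.
\]
Since $1-\bar u\ge0$ and $K\ge1$, it follows that $1-\bar u+v\ge c'(1-\pi_0)/K$. Inserting this in \eqref{gain2} completes the proof.
\end{proof}

The inequality in Lemma~\ref{onevariable} is not homogeneous. To remedy this, for a continuous function $F\ge0$ on $\T^\infty$ we define
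\[
\M(F)=\inf_{t>0}\ t\int_{\T^\infty}\Psi(F/t).
\]
Then $\M(\lambda F)=\lambda\M(F)$ for $\lambda>0$. By \eqref{elementary},
\begin{equation}\label{equiv}
\int F\le\M(F)\le2\int F.
\end{equation}

\begin{lemma}\label{step}
There is $0<c_1\le1$, depending only on $p$, such that every analytic polynomial $f=\sum_iz_1^if_i(z_2,z_3,\ldots)$ and all positive numbers $(\pi_i)_{i\ge0}$ with sum $1$ satisfy
\[
\sum_{i\ge0}\pi_i^{1-\tau}w_i^\tau\,\M(|f_i|^p)+c_1(1-\pi_0)|f(0)|^p\le\M(|f|^p).
\]
\end{lemma}
\begin{proof}
Assume that $f\neq0$, and let $F=|f|^p$. The function $t\mapsto t\int\Psi(F/t)$ is convex, and its derivative is
\[
\varepsilon\Big(3-\int\sqrt{1+F/t}-\int\frac1{\sqrt{1+F/t}}\Big).
\]
This tends to $-\infty$ as $t\to0$ and to $\varepsilon$ as $t\to\infty$. So the infimum defining $\M(F)$ is attained at a zero $t$ of the derivative. For this $t$,
\begin{equation}\label{scale}
2\le\int\sqrt{1+F/t}\le3.
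\end{equation}

Write $z'=(z_2,z_3,\ldots)$ and $m(z')=\int_\T F(z_1,z')\,dz_1$. Apply Lemma~\ref{onevariable} to $t^{-1/p}f(\cdot,z')$, multiply by $t$ and integrate in $z'$. By the definition of $\M$ we obtain
\[
\sum_i\pi_i\,\M\big((w_i/\pi_i)^\tau|f_i|^p\big)+c\,(1-\pi_0)\,t\int\gamma(m/t)\,dz'\le\M(F).
\]
By homogeneity, the first sum is the one in the statement. By concavity and \eqref{scale}, $\int\sqrt{1+m/t}\,dz'\ge2$. Hence \eqref{elementary} gives $\int\gamma(m/t)\,dz'\ge(2-\sqrt2)/4\ge1/8$.

Finally, $|f|^{p/2}$ is subharmonic in each variable, so $|f(0)|^{p/2}\le\int\sqrt F\le3\sqrt t$ by \eqref{scale}. Thus $t\ge|f(0)|^p/9$, and we can take $c_1=\min\{c/72,1\}$.
\end{proof}

We can now prove the theorem. Let $f=\sum a_nz^{\alpha(n)}$ be a polynomial in the first $N$ variables. Put $S_0=\{1\}$ and $S_k=\{n\colon P(n)\le\pr_k\}$. Expanding $f$ in the first $k$ variables, we write
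\[
f=\sum_{n\in S_k}z^{\alpha(n)}f_{k,n}(z_{k+1},z_{k+2},\ldots).
\]
Then $f_{k,n}(0)=a_n$, and for $n\in S_{k-1}$ we have
\begin{equation}\label{expand}
f_{k-1,n}=\sum_{i\ge0}z_k^i\,f_{k,n\pr_k^i}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}\ref{maina}]
For $n\in S_k$, consider the mass that remains at $n$ after the first $k$ primes have been used:
\[
\mu_k(n)=\mu(n)-\sum_{m\in\ch(n)\cap S_k}\mu(m).
\]
It is positive because $\mu$ is a flow. If $k$ is the least index with $n\in S_k$, then $\mu_k(n)=\mu(n)$. Therefore
\[
\mu_{k-1}(n)=\sum_{i\ge0}\mu_k(n\pr_k^i)\qquad\text{for }n\in S_{k-1}.
\]
Define $b_n=\omega_p(n)^\tau|a_n|^p$ and
\[
E_k=\sum_{n\in S_k}\mu_k(n)^{1-\tau}\omega_p(n)^\tau\,\M(|f_{k,n}|^p).
\]
For $n\in S_{k-1}$, apply Lemma~\ref{step} to \eqref{expand} with $\pi_i=\mu_k(n\pr_k^i)/\mu_{k-1}(n)$. Multiply the result by $\mu_{k-1}(n)^{1-\tau}\omega_p(n)^\tau$ and sum over $n$. Since $\omega_p(n\pr_k^i)=\omega_p(n)w_i$ and $1-\pi_0\ge1-\pi_0^{1-\tau}$, we get
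\[
E_k+c_1\sum_{n\in S_{k-1}}\big(\mu_{k-1}(n)^{1-\tau}-\mu_k(n)^{1-\tau}\big)b_n\le E_{k-1}.
\]
Adding these inequalities for $k=1,\ldots,N$ gives
\[
E_N+c_1\sum_{n\in S_N}\big(\mu(n)^{1-\tau}-\mu_N(n)^{1-\tau}\big)b_n\le E_0.
\]
Now $f_{N,n}=a_n$, so \eqref{equiv} gives $E_N\ge\sum_{n\in S_N}\mu_N(n)^{1-\tau}b_n$. It also gives $E_0\le2\|f\|_p^p$. As $c_1\le1$, we conclude that
\[
\sum_n\mu(n)^{1-\tau}b_n\le\frac2{c_1}\|f\|_p^p.\qedhere
\]
\end{proof}

The case $p>2$ is easier, because the surplus can be taken from a smaller $L_q$ norm.

\begin{proof}[Proof of Theorem~\ref{main}\ref{mainb}]
Let $q=\max\{2,p-1\}$ and $\lambda=(p/q)^{p/2}>1$, and write $\mathcal R(h)=\|h\|_p^p+\|h\|_q^p$. For each $n$, let $f^{(n)}=f_{k,n}$, where $k$ is the least index with $n\in S_k$. Then $f^{(1)}=f$, and iterating \eqref{expand} gives
\[
f^{(n)}=a_n+g,\qquad g=\sum_{m\in\ch(n)}z^{\alpha(m/n)}f^{(m)}.
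\]
Apply the first inequality of Proposition~\ref{tensor} to $g$ in the variable $z_{k+1}$. Apply it again, in the variable $z_{k+2}$, to the part of $g$ that does not depend on $z_{k+1}$, and so on. We do this for both exponents $p$ and $q$. Since $\omega_q(\pr^i)\le(q/p)\,\omega_p(\pr^i)$ for $i\ge1$, we obtain
\[
\|g\|_p^2\le\sum_{m\in\ch(n)}\omega_p(m/n)\|f^{(m)}\|_p^2,\qquad\frac pq\|g\|_q^2\le\sum_{m\in\ch(n)}\omega_p(m/n)\|f^{(m)}\|_q^2.
\]
By H\"older's inequality and the flow condition,
\begin{equation}\label{children}
\|g\|_p^p+\lambda\|g\|_q^p\le\mu(n)^{\frac p2-1}\sum_{m\in\ch(n)}\mu(m)^{1-\frac p2}\omega_p(m/n)^{\frac p2}\,\mathcal R(f^{(m)}).
\end{equation}

Next we use $(x+y)^p\le y^p+C(xy^{p-1}+x^p)$ for $x,y\ge0$, together with $\|g\|_{p-1}\le\|g\|_q$. By Young's inequality,
\begin{equation}\label{constant}
\mathcal R(f^{(n)})\le\mathcal R(g)+C\big(|a_n|\|g\|_q^{p-1}+|a_n|^p\big)\le\|g\|_p^p+\lambda\|g\|_q^p+C'|a_n|^p.
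\end{equation}
Put $T(n)=\mu(n)^{1-p/2}\omega_p(n)^{p/2}\mathcal R(f^{(n)})$. Since $\omega_p(m)=\omega_p(n)\omega_p(m/n)$ for $m\in\ch(n)$, \eqref{children} and \eqref{constant} yield
\[
T(n)\le C'\mu(n)^{1-\frac p2}\omega_p(n)^{\frac p2}|a_n|^p+\sum_{m\in\ch(n)}T(m).
\]
Only finitely many of the $T(n)$ are nonzero. Summing over $n$, every $T(m)$ with $m>1$ cancels. Since $\|f\|_p^p\le T(1)$, the theorem follows.
\end{proof}

\end{document}
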